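\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\res}{res}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\X}{\mathbf X}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\half}{\tfrac12}

\title{Quantum skewness on quaternion algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

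\begin{abstract}
We evaluate, with a power saving, the third moment of the microlocal lifts of Hecke--Maass forms on the compact hyperbolic surface attached to a maximal order in a rational quaternion algebra. The limit is the integrated three-point correlation of the geodesic flow, multiplied by one central $L$-value for each observable. We prove an analogous formula for holomorphic forms. The proof realizes the diagonal part of an observable as the restriction of a residual Eisenstein series on an inner form of $\Sp_4$. The third moment then becomes a secondary term, produced by the cusp, in an equidistribution problem on that group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\mu_\pi$ run over the microlocal lifts of the Hecke--Maass forms on an arithmetic hyperbolic surface, with Laplace eigenvalues $1/4+t_\pi^2$. Their fluctuations are described by the sums
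\begin{equation}\label{eq:npoint}
\sum_{t_\pi\asymp T}\mu_\pi(\Psi_1)\cdots\mu_\pi(\Psi_n),
\end{equation}
where the $\Psi_i$ are fixed observables of mean zero. The case $n=1$ is governed by the trace formula. The case $n=2$ is the quantum variance. It was determined for the modular surface in work of Luo, Sarnak and Zhao \cite{LS,Zh,SZ}, and for compact surfaces by Nelson \cite{N}, who raises the problem for general $n$ in \cite[\S1.2]{N}. To our knowledge, no asymptotic formula has been known for $n\geq3$ and square-integrable observables on any hyperbolic surface.

This article treats the case $n=3$. There are about $T^2$ terms in \eqref{eq:npoint}, and $\mu_\pi(\Psi)$ has size $T^{-1/2}$ in mean square. For $n=3$, the variance theorems bound the sum by $T^{1+o(1)}$, and the Lindel\"of hypothesis improves this to $T^{1/2+o(1)}$. Anything smaller requires cancellation among the \emph{signs} of the $\mu_\pi(\Psi)$, which the triple product formula \cite{Wat} does not see. Independent random signs would give a sum of size about $T^{-1/2}$. We show that the sum, suitably weighted, tends to an explicit constant.

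\subsection{Eisenstein series and diagonal matrix elements}
Regard $\Psi$ as a multiplication operator. The numbers $\mu_\pi(\Psi)$ are entries of the diagonal blocks of its matrix. By Rankin--Selberg theory, these blocks are isolated by the residue at $s=1/2$ of the operator-valued series $\sum_n n^{-s-3/2}\,\mathcal T_n\Psi\mathcal T_n$, where the $\mathcal T_n$ are the Hecke operators. After a frequency cutoff, the kernel of this series is the restriction of an Eisenstein series on a larger group. Moving the cutoff to frequency $T$ amounts to translating that Eisenstein series. Thus a single automorphic form encodes the diagonal matrix elements at all frequencies, together with their signs.

\subsection{Setup and notation}\label{sec:setup}
Let $B$ be a quaternion division algebra over $\Q$, with a fixed isomorphism $B\otimes\R=M_2(\R)$. Let $S$ be its set of ramified primes, $D=\prod_{p\in S}p$, and $\OO$ a maximal order. We write $\OO_n$ for the elements of $\OO$ of reduced norm $n$, $\OO^1=\OO_1$, and $\OO^0$ for the elements of trace zero. The one-sided ideals of $\OO$ are principal, $\OO_{-1}\neq\emptyset$, and $\tr\OO=\Z$ (see \cite{Vo}).

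Put $G=\PGL_2(\R)$. Let $\Gamma$, $K$, $K^1$ be the images in $G$ of $\OO^\times$, $\mathrm O(2)$, $\mathrm{SO}(2)$. The compact space
\[
\X=\Gamma\backslash G=\OO^1\backslash\SL_2(\R)
\]
is the unit cotangent bundle of the surface $\X/K^1$. The group $\GL_2(\R)$ acts on functions by $g\Phi(x)=\Phi(xg)$. On the Lie algebra $\g$ we use
\[
Y=\begin{pmatrix}y_1/2&y_2\\y_3&-y_1/2\end{pmatrix},\qquad dY=dy_1\,dy_2\,dy_3,\qquad \langle Y,\xi\rangle=\sum y_j\xi_j\quad(\xi\in\R^3).
\]
Measures on $\SL_2(\R)$ and $\X$ are normalized to match $dY$ at the origin. The volume of $\X$ is then $\pi$ times the hyperbolic area of $\X/K^1$, namely
\[
V=2\zeta(2)\prod_{p\in S}(p-1).
\]

The Hecke operators $\mathcal T_n\Phi(x)=\sum_{\alpha\in\OO^1\backslash\OO_n}\Phi(\alpha x)$ are self-adjoint, and $\mathcal T_p$ is an involution for $p\in S$. The orthogonal complement of the constants in $L^2(\X)$ is the sum of a set $A_0$ of Hecke eigenspaces $\pi$. Each is irreducible under $G$ and stable under complex conjugation. We write $\tau_\pi(n)$ for the eigenvalue of $\mathcal T_n$ and $P_\pi$ for the projection onto $\pi$. We put
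\[
\iota_\pi=L^S(1,\ad\pi),
\]
where $L^S$ and $\zeta^S$ omit the Euler factors at $S$ and at infinity.

We define
\[
W=\frac1{2i}\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad E_\pm=\frac1{2i}\begin{pmatrix}1&\pm i\\\pm i&-1\end{pmatrix},\qquad \Lambda=W^2-\frac{E_+E_-+E_-E_+}{2}+\frac14.
\]
A \emph{weight} is an eigenvalue of $W$, and is an integer. The operator $\Lambda$ acts on $\pi$ by a real scalar $\Lambda_\pi$. Set $t_\pi=|\Lambda_\pi|^{1/2}$.

If $\Lambda_\pi<0$, then a unit vector $\varphi_0\in\pi$ of weight zero is a Hecke--Maass form of eigenvalue $1/4+t_\pi^2$. Define $\varphi_q$ by $iE_\pm\varphi_q=(\half+it_\pi\pm q)\varphi_{q\pm1}$. Zelditch's microlocal lift \cite{Ze} is
\[
\mu_\pi(\Psi)=\sum_{q\in\Z}\langle\Psi\varphi_0,\varphi_q\rangle\qquad(\Psi\text{ smooth and $K$-finite}).
\]
For a function $\Psi$ on the surface, it equals $\int\Psi|\varphi_0|^2$.

An \emph{eigenfunction} is a $K$-finite vector in some $\sigma\in A_0$. Let $\epsilon=\diag(-1,1)$ and $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. We call $\sigma$ \emph{even} if $\tau_\sigma(p)=1$ for all $p\in S$, and $\sigma$ either has a nonzero $K$-invariant vector or is a discrete series of even lowest weight. The other $\sigma$ are annihilated by every $\mu_\pi$ (see \cite{N}). We write $\Psi^\sym$ for the average of $\Psi$ over $\{1,\epsilon,w,\epsilon w\}$.

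Finally, let $g_u=\diag(e^{u/2},e^{-u/2})$ be the geodesic flow. The \emph{classical third cumulant} of three mean-zero observables is
\[
C(\Psi_1,\Psi_2,\Psi_3)=\int_{\R^2}\Big(\frac1V\int_\X g_{u_1}\Psi_1\cdot g_{u_2}\Psi_2\cdot\Psi_3\Big)du_1\,du_2.
\]
The outer integral converges absolutely (\S\ref{sec:decay}).

\subsection{Main result}
Fix eigenfunctions $\Psi_i\in\sigma_i$ $(i=1,2,3)$, with each $\sigma_i$ even. The $\sigma_i$ need not be distinct. Put
\[
\mathcal L=\prod_{i=1}^3L^S(\half,\sigma_i),\qquad c_B=\frac{4^{\#S}}{D}\prod_{p\in S}\Big(1+\frac1p\Big).
\]

\begin{theorem}[Third moment of microlocal lifts]\label{thm:maass}
There is $\delta>0$, depending at most on $B$, such that for each fixed $k\in C_c^\infty(0,\infty)$,
\[
\sum_{\substack{\pi\in A_0\\\Lambda_\pi<0}}\iota_\pi^2\,k\Big(\frac{t_\pi}T\Big)\prod_{i=1}^3\mu_\pi(\Psi_i)
=c_B\,\mathcal L\,C(\Psi_1^\sym,\Psi_2^\sym,\Psi_3^\sym)\int_0^\infty k(t)\frac{dt}t+O(T^{-\delta}).
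\]
\end{theorem}

\begin{remark}
Suppose instead that $k\in C_c^\infty[0,\infty)$ equals $1$ near zero. Applying the theorem to $k(t)-k(2t)$ and telescoping, we find that the sum equals $c_B\mathcal L\,C(\Psi_1^\sym,\Psi_2^\sym,\Psi_3^\sym)\log T+O(1)$.
\end{remark}

\begin{remark}
Feingold and Peres \cite{FP} predicted that the variance of matrix elements is governed by the classical two-point function. The extended eigenstate thermalization hypothesis of Foini and Kurchan \cite{FK} suggests a similar relation at each order. Theorem \ref{thm:maass} proves such a relation at third order, with an arithmetic correction. We compare constants in \S\ref{sec:heur}.
\end{remark}

\begin{remark}
The weights $\iota_\pi^2=t_\pi^{o(1)}$ are the squares of those in \cite{N}. Because of the amount of cancellation in the sum, we do not know how to remove them, or how to make the cutoff sharp.
\end{remark}

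\subsection{The holomorphic analogue}
If $\Lambda_\pi>0$ and $\pi$ is a discrete series, then its lowest weight is $t_\pi+1/2$. A unit vector $\varphi_\pi$ of that weight is a holomorphic eigenform of classical weight $2t_\pi+1$. We put $\mu_\pi(\Psi)=\int\Psi|\varphi_\pi|^2$.

\begin{theorem}[Third moment for holomorphic forms]\label{thm:hol}
Suppose that the $\Psi_i$ are $K$-invariant. With $\delta$ and $k$ as above,
\[
\sum_{\substack{\pi\in A_0\\\text{\rm discrete series}}}\iota_\pi^2\,k\Big(\frac{t_\pi}T\Big)\prod_{i=1}^3\mu_\pi(\Psi_i)
=\pi^2c_B\,\mathcal L\cdot\frac1V\int_\X\Psi_1\Psi_2\Psi_3\cdot\int_0^\infty k(t)\frac{dt}t+O(T^{-\delta}).
\]
\end{theorem}

\begin{remark}
On every such surface, the limit is nonzero for some triples. Indeed, the square of a real Hecke--Maass form is nonconstant. Each of its nonconstant spectral components is even and $K$-invariant, and has nonzero central $L$-value by \cite{Wat}. Let $\Psi_1=\Psi_2$ be one such component, and let $\Psi_3$ be a nonconstant component of $\Psi_1^2$.
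\end{remark}

\subsection{A cubic trace formula}\label{sec:cubic}
Both theorems follow from one statement about general frequency cutoffs. Fix a small neighborhood of the identity in $\SL_2(\R)$. A family of smooth functions $\kappa_T$ supported there is \emph{admissible} if
\[
\kappa_T(\exp Y)=T^3\phi_T(TY),\qquad \phi_T=\phi+O(1/T)\ \text{ in the Schwartz space }\mathcal S(\g).
\]
Its \emph{operator} on $L^2(\X)$ is $A\Phi=\int\kappa_T(u)\,u\Phi\,du$. Its \emph{symbol} is $a(\xi)=\int\phi(Y)e^{i\langle Y,\xi\rangle}dY$.

Put $t(\xi)=|\xi_1^2+\xi_2\xi_3|^{1/2}$. If $t(\xi)\neq0$, the stabilizer of $\xi$ in $G$ is conjugate either to $H=\{\diag(y,1)\}$ or to $K^1$. We give $H$ the measure $dy/|y|$, and $K^1$ total mass $2\pi$. The set $\mathcal W_\xi$ of elements sending $\xi$ to $-\xi$ is a coset of the stabilizer, and so inherits a measure. Define
\[
C_\xi=\int_{\mathcal W_\xi}\int_{\mathcal W_\xi}\Big(\frac1V\int_\X w_1\Psi_1\cdot w_2\Psi_2\cdot\Psi_3\Big)dw_1\,dw_2 .
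\]
We abbreviate $\Psi^\pi=P_\pi\Psi P_\pi$.

\begin{theorem}\label{thm:cubic}
Let $A_1,A_2$ be the operators of two admissible families, with symbols $a_1,a_2$. Then
\[
\frac1T\sum_{\pi\in A_0}\iota_\pi^2\tr\big(\Psi_3^\pi\,\Psi_1^\pi A_1A_2^*\,\Psi_2^\pi\big)
=\frac{c_B\mathcal L}{16\pi}\int_{\R^3}a_1(\xi)\overline{a_2(\xi)}\,C_\xi\,\frac{d\xi}{t(\xi)^2}+O(T^{-\delta}).
\]
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{thm:cubic}}
Let $U$ be the unitary group of the hermitian form $\diag(1,-1)$ over $B$. Then $U(\R)\cong\Sp_4(\R)$, and the arithmetic quotient of $U(\R)$ contains $\X\times\X$. That quotient has a cusp, although $\X$ does not.

We show that the kernel of $\sum_\pi\iota_\pi\Psi^\pi A$ is $T\,\mathcal R(\diag(x,y)a_T)$. Here $\mathcal R$ is an essentially fixed residual Eisenstein series, and $a_T$ is a one-parameter subgroup. The left side of Theorem \ref{thm:cubic} is therefore
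\[
T\int_{\X\times\X}(\mathcal R_1\overline{\mathcal R_2})(\diag(x,y)a_T)\,\Psi_3(x)\,dx\,dy .
\]
The translates of $\X\times\X$ equidistribute and $\Psi_3$ has mean zero, so the usual main term vanishes. We need the next term, which has order $1/T$.

We split $\mathcal R_1\overline{\mathcal R_2}$ into its growing part in the cusp and a rapidly decreasing remainder. The remainder contributes $O(T^{-1-\delta})$ to the integral, by counting points on a quadric in eight variables. The growing part unfolds. Two of the central values come from the constant terms of $\mathcal R_1$ and $\mathcal R_2$, and the third comes from the unfolding. The integrals over $\mathcal W_\xi$ come from the archimedean intertwining operator.

\subsection{Deduction of Theorem \ref{thm:maass} from Theorem \ref{thm:cubic}}
The entries of $\Psi^\pi$, for $\Psi\in\sigma$, are multiples of one number depending on $(\pi,\sigma)$. A leading-order approximation to the multipliers would not suffice, since its error would swamp the main term. We therefore expand them to all orders, and use Theorem \ref{thm:cubic} itself to bound the lower-order terms.

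\subsection{Related work}
The closest earlier work is \cite{N}, whose setting we adopt over $\Q$. We take from it the idea that a frequency cutoff should become a translate of a fixed vector, and the use of raising and lowering operators to compare cutoffs with microlocal lifts. The global argument of \cite{N} rests on Parseval's identity for theta lifts, and so is quadratic in nature.

Das and Khan \cite{DK} evaluated the third moment of symmetric square $L$-functions. By unfolding, such values are matrix elements of Eisenstein series on the modular surface. For the quantized cat map, higher moments were studied in \cite{KR,Ro}. The cubic moment $\int\Psi\varphi^3$ of a single form \cite{Hu} is a different problem.

Our residues are non-cuspidal Saito--Kurokawa lifts in the sense of Piatetski-Shapiro \cite{PS}. Proposition \ref{prop:restrict} is an elementary instance of the Rankin--Selberg integrals for orthogonal groups \cite{GPSR}. Ichino \cite{I} related pullbacks of holomorphic Saito--Kurokawa lifts to central values; see \cite{LY} for their restriction norms. Our treatment of the cusp is in the spirit of Zagier \cite{Za}, and the passage between periods and lattice points follows \cite{DRS}.

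\part{Cubic statistics and Eisenstein series}

\section{General notation}
Implied constants may depend on $B$, the $\Psi_i$, and any fixed test functions. For $b\in\GL_2(\R)$, we let $\|b\|\geq1$ denote the ratio of its singular values.

\subsection{Hecke series}
For $(n,D)=1$, let $\mathcal T_n^*$ be the part of $\mathcal T_n$ coming from elements of $\OO_n$ divisible by no integer greater than one. Let $\tau_\sigma^*(n)$ be its eigenvalue. Since $\mathcal T_n=\sum_{d^2\mid n}\mathcal T^*_{n/d^2}$,
\begin{equation}\label{eq:primitive}
\sum_{(n,D)=1}\tau_\sigma^*(n)\,n^{-s-1/2}=\frac{L^S(s,\sigma)}{\zeta^S(2s+1)}.
\end{equation}

\subsection{The unitary group}
On row vectors in $B^2$, put
\[
h\big((\alpha,\beta),(\alpha',\beta')\big)=\alpha\overline{\alpha'}-\beta\overline{\beta'},\qquad Q(v)=h(v,v).
\]
Let $U$ be the subgroup of $\GL_2(B)$ preserving $h$, acting on the right, and let $\Gamma_U=U\cap\GL_2(\OO)$.

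A real vector $v$ is a $2\times4$ matrix, and $Q(v)$ is a symplectic product of its rows. Thus $U(\R)\cong\Sp_4(\R)$, and this group is transitive on the rank two vectors in each level set of $Q$. Let $\mathcal C$ be the set of real rank two vectors with $Q(v)=0$. On $\mathcal C$ we define
\[
\htt(v)=\det(vv^{t})^{-1/2},\qquad\text{so that}\quad\htt(bv)=|\nr b|^{-1}\htt(v).
\]
By the Cauchy--Binet formula, $1/\htt(v)$ is the norm of the vector of $2\times2$ minors of $v$, and
\begin{equation}\label{eq:separate}
\htt(v)\htt(v')\,|\nr h(v,v')|\leq1 .
\end{equation}

For $Y\in\g$, put
\[
v_0=(1,1),\qquad v_\infty=(-\half,\half),\qquad v(Y)=v_0+Yv_\infty=(1-Y/2,\,1+Y/2).
\]
Define $a_T\in U(\R)$ by $v_0a_T=T^{-1/2}v_0$ and $v_\infty a_T=T^{1/2}v_\infty$. Then
\begin{equation}\label{eq:dilate}
v(Y)a_T=T^{-1/2}v(TY).
\end{equation}
The stabilizer $N$ of $v_0$ consists of the maps $n(Z):v\mapsto v+h(v,v_0)Zv_0$, with $Z\in\g$. We have $n(Z)\in\Gamma_U$ exactly when $Z\in\OO^0$. The lattice $\OO^0$ has covolume $2D$. (The covolume would be $2$ for $M_2(\Z)$, the order $\OO$ has $D$ times the covolume of $M_2(\Z)$, and both have trace $\Z$.)

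Call $(\alpha,\beta)\in\OO^2$ \emph{primitive} if $\alpha\OO+\beta\OO=\OO$. Every line $Bv$ contains a primitive vector, unique up to $\OO^\times$.

\begin{lemma}\label{lem:orbits}
$\Gamma_U$ is transitive on the primitive vectors with $Q(v)=0$, and on the vectors $v\in\OO^2$ with $Q(v)=1$.
\end{lemma}

\begin{proof}
If $v$ is primitive, there is $v'\in\OO^2$ with $h(v,v')=1$. If also $Q(v)=0$, then $Q(v'+zv)=Q(v')+\tr z$, so we may arrange that $Q(v')=0$. Then $(v,v')$ is a basis of $\OO^2$ whose Gram matrix does not depend on $v$.

If $Q(v)=1$, then $\OO^2=\OO v\oplus v^\perp$. The second summand is free and unimodular, so it has a generator $v'$ with $Q(v')=\pm1$. Multiplying $v'$ by a unit, we may take the sign to be $-1$.
\end{proof}

In particular, $\Gamma_U\backslash U(\R)$ has one cusp. Since $\X$ is compact, reduction theory covers this quotient by a Siegel set $\{n a_Tg:T\geq1\}$, where $n\in N$ and $g\in U(\R)$ range over compact sets.

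\section{Local preliminaries}

\subsection{Decay of correlations}\label{sec:decay}
Let $\Phi,\Psi\in C^\infty(\X)$, with $\Psi$ of mean zero. The Jacquet--Langlands correspondence and the Kim--Sarnak bound \cite{Ki} give
\begin{equation}\label{eq:two}
\int_\X b\Phi\cdot\Psi\ll\|b\|^{-1/3}.
\end{equation}
There is also $\eta>0$ such that
\begin{equation}\label{eq:three}
\int_\X b_1\Psi_1\cdot b_2\Psi_2\cdot\Psi_3\ll(\|b_1\|\,\|b_2\|)^{-\eta}.
\end{equation}
In both cases, the constant is bounded by a product of Sobolev norms.

To see \eqref{eq:three}, note that \cite[Thm.~1.1]{BEG} gives exponential decay in the \emph{smallest} distance between the points $1,b_1,b_2$. Suppose that this distance is a small fraction of the largest one. We then treat the two nearby factors as a single function, and apply \eqref{eq:two}.

\subsection{Induced representations}\label{sec:induced}
For $\sigma\in A_0$, let $I(\sigma,s)$ be the Fr\'echet space of smooth maps $f:\mathcal C\to\sigma^\infty$ such that
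\[
f(bv)=|\nr b|^{-s-3/2}\,b\,f(v)\qquad(b\in\GL_2(\R)).
\]
This is a smooth representation of $U(\R)$ of moderate growth, induced from the Siegel parabolic subgroup.

An element $f$ is determined by the function $Y\mapsto f(v(Y))$. In this way, $\mathcal S(\g,\sigma^\infty)$ embeds continuously in $I(\sigma,s)$. This is clear for functions supported in a fixed cube. The general case follows from a partition of unity and moderate growth, since translations in $Y$ are given by unipotent elements of $U(\R)$.

The standard intertwining operator $M:I(\sigma,s)\to I(\sigma,-s)$ is
\begin{equation}\label{eq:M}
Mf(v_0g)=\int_\g f\big((Zv_0-v_\infty)g\big)\,dZ .
\end{equation}
It converges for large $\Re s$ and continues meromorphically \cite[Ch.~10]{Wal}. Let $g$ fix $v_\infty$ and send $v_0$ to $v(Y)$. Then $(Zv_0-v_\infty)g=Z\,v(Y-Z^{-1})$. The substitution $Z\mapsto-Z^{-1}=Z/\nr Z$ has Jacobian $|\nr Z|^{-3}$, so
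\begin{equation}\label{eq:Mconv}
Mf(v(Y))=\int_\g|\nr Z|^{s-3/2}\,Z\,f(v(Y+Z))\,dZ .
\end{equation}
Here $Z$ acts on $\sigma$ as an element of $\GL_2(\R)$.

We shall use two elementary facts repeatedly. First, any $v\in\mathcal C$ can be written as $bv'$, where $v'$ has orthonormal rows. Then
\begin{equation}\label{eq:iwasawa}
|\nr b|=\htt(v)^{-1},\qquad\|b\|\asymp|v|^2\htt(v).
\end{equation}
Second, cylindrical coordinates show that for any interval $J$,
\begin{equation}\label{eq:volume}
\operatorname{vol}\{Y\in\g:|Y|\leq r,\ \nr Y\in J\}\ll r|J| .
\end{equation}

As a first application, pair \eqref{eq:M} with a smooth vector. We have $1/\htt(Zv_0-v_\infty)\asymp1+|Z|+|\nr Z|$. By \eqref{eq:two}, \eqref{eq:iwasawa} and \eqref{eq:volume}, the shell $|Z|\asymp r\geq1$ contributes $O(r^{1/6-\Re s})$ when $\Re s>0$. Hence $M$ has no pole in $\Re s>1/6$.

\subsection{Height integrals}
Let $c:\mathcal C\to C^\infty(\X)$ be a smooth map with $c(bv)=|\nr b|^{-2}b\,c(v)$. Put $\lambda(v)=\int_\X c(v)\Psi_3$.

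\begin{lemma}\label{lem:height}
The integral $\int_\g\lambda(v(Y))\,dY$ converges absolutely and is continuous in $c$. As $T\to\infty$,
\begin{align}
\int_{\SL_2(\R)}|\lambda((1,u)a_T)|\,\htt((1,u)a_T)^{-1/4}\,du&\ll T^{-5/4},\label{eq:h1}\\
\int_{\SL_2(\R)}\lambda((1,u)a_T)\,du&=\frac1T\int_\g\lambda(v(Y))\,dY+O(T^{-4/3}).\label{eq:h2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:two} and \eqref{eq:iwasawa},
\begin{equation}\label{eq:majorant}
\lambda(v)\ll\htt(v)^{5/3}|v|^{-2/3}\ll\htt(v)^2 .
\end{equation}
We have $1/\htt(v(Y))\asymp1+|Y|+|\nr Y|$. By \eqref{eq:volume}, the shell $|Y|\asymp r\geq1$ contributes $O(r^{-1/3})$ to $\int|\lambda(v(Y))|\,dY$. This proves the first assertion.

Now let $v=(1,u)a_T=\half T^{-1/2}(1+u)v_0+T^{1/2}(u-1)v_\infty$. Write $u^0$ for the traceless part of $u$. Computing minors in the basis $v_0,v_\infty$ gives
\[
1/\htt(v)\asymp T^{-1}|2+\tr u|+|u^0|+T|2-\tr u| .
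\]
Let $z\in\{0,1/4\}$. We integrate $\htt(v)^{-z}$ times the first majorant in \eqref{eq:majorant}. The region $|u-1|\leq1/T$, where $\htt(v)\ll T$, contributes $O(T^{-1-z})$.

On a shell $|u-1|\asymp r\geq1/T$, we have $|v|^2\gg Tr^2$ and $1/\htt(v)\gg r+T|2-\tr u|$. Haar measure is a constant multiple of $\delta_0(\nr u^0+(\tr u)^2/4-1)\,du^0\,d(\tr u)$, where $\delta_0$ is the Dirac measure. By \eqref{eq:volume}, the part of the shell with $|2-\tr u|\leq\nu$ therefore has measure $O(r\nu)$. So the shell contributes
\begin{equation}\label{eq:shell}
\ll\sum_{\nu\geq r/T\ \text{dyadic}}r\nu\,(T\nu)^{z-5/3}(Tr^2)^{-1/3}\ll T^{-4/3}r^{z-1/3}.
\end{equation}
Summing over dyadic $r$, with $z=1/4$, proves \eqref{eq:h1}.

For \eqref{eq:h2}, take $z=0$. By \eqref{eq:shell}, we may restrict to $u=b^{-1}(1+Y/2)$, where $b=1-Y/2$ and $|Y|\leq1/10$. There $du=(1+O(|Y|))\,dY$ and $(1,u)=b^{-1}v(Y)$, so
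\[
\lambda((1,u)a_T)=|\nr b|^2\int_\X c(v(Y)a_T)\cdot b\Psi_3 .
\]
The Sobolev norms of $b\Psi_3-\Psi_3$ are $O(|Y|)$. Replacing $b$ by $1$ and $du$ by $dY$ thus costs $O(|Y|)$ times the majorant. By \eqref{eq:shell}, the total cost is $O(T^{-4/3})$. By \eqref{eq:dilate}, what remains is $T^{-1}\int_{|Y|\leq T/10}\lambda(v(Y))\,dY$. Completing this integral costs another $O(T^{-4/3})$.
\end{proof}

\subsection{The main term integral}
For $f_i\in I(\sigma_i,\half)$, define
\[
J(f_1,f_2)=\int_\g\int_\X Mf_1(v(Y))\cdot\overline{Mf_2(v(Y))}\cdot\Psi_3\;dY .
\]
By Lemma \ref{lem:height}, applied to $c=Mf_1\cdot\overline{Mf_2}$, this is a continuous sesquilinear form.

\begin{lemma}\label{lem:J}
Suppose that $f_1(v(Y))=\phi_1(Y)\Psi_1$ and $f_2(v(Y))=\phi_2(Y)\overline{\Psi_2}$, with $\phi_i\in\mathcal S(\g)$. Let $a_i$ be the Fourier transform of $\phi_i$, as in \S\ref{sec:cubic}. Then
\[
J(f_1,f_2)=\frac V{2\pi}\int_{\R^3}a_1(\xi)\overline{a_2(\xi)}\,C_\xi\,\frac{d\xi}{t(\xi)^2},
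\]
and the integral converges absolutely.
\end{lemma}

\begin{proof}
Put $\Phi(Z_1,Z_2)=\int_\X Z_1\Psi_1\cdot Z_2\Psi_2\cdot\Psi_3$. Write $Z=r\omega$, with $r\in\R$ and $\omega$ on the unit sphere modulo $\pm1$, so that $dZ=r^2dr\,d\omega$. Then $\Phi$ depends only on $(\omega_1,\omega_2)$, and \eqref{eq:three} gives $\Phi\ll|\nr\omega_1\nr\omega_2|^\eta$.

Insert \eqref{eq:Mconv}, with a large parameter $s$, into the inner integral of $J$. The resulting integral over $(Z_1,Z_2)$ converges absolutely for $s>\max(0,\half-\eta)$. By analytic continuation, the formula remains valid at $s=1/2$. Hence
\[
J=\iint\Phi(\omega_1,\omega_2)\Big(\int_{\R^2}\psi(r_1\omega_1-r_2\omega_2)\,dr_1\,dr_2\Big)\frac{d\omega_1\,d\omega_2}{|\nr\omega_1\nr\omega_2|},
\]
where $\psi(Z)=\int\phi_1(Y+Z)\overline{\phi_2(Y)}\,dY$.

We check absolute convergence. Even with $|\phi_i|$ in place of $\phi_i$, the integral in parentheses is $O(1/\operatorname{dist}(\omega_1,\omega_2))$. The function $\nr$ vanishes simply along a smooth conic. In coordinates $(x,y)$ with $x=\nr\omega$, integration in the $y$ variables leaves $|x_1x_2|^{\eta-1}(1+|\log|x_1-x_2||)$, which is integrable. The same bound justifies the next interchange.

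By Fourier inversion, the integral in parentheses equals
\[
\frac1{2\pi}\int a_1(\xi)\overline{a_2(\xi)}\,\delta_0(\langle\omega_1,\xi\rangle)\,\delta_0(\langle\omega_2,\xi\rangle)\,d\xi .
\]
The invertible $\omega$ with $\langle\omega,\xi\rangle=0$ are exactly the elements of $\mathcal W_\xi$. It remains to show that
\[
\delta_0(\langle\omega,\xi\rangle)\,\frac{d\omega}{|\nr\omega|}=\frac{dw}{t(\xi)} .
\]
The density on the left is homogeneous of degree $-3$ in $\omega$. It may therefore be computed in any chart, and the identity is $G$-equivariant. There are two cases.

For $\xi=(t,0,0)$, take $(y_1,y_2,y_3)=(x,y,1)$. Then $d\omega=dx\,dy$, and the measure is $dy/(t|y|)$ on $Hw$.

For $\xi=(0,t,-t)$, take $(y_1,y_2,y_3)=(2\cos\theta,\sin\theta+x,\sin\theta-x)$, with $0\leq\theta<\pi$. Then $d\omega=4\,d\theta\,dx$, and the measure is $2\,d\theta/t$, of total mass $2\pi/t$.
\end{proof}

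\section{Global preliminaries}
In this section, $\sigma\in A_0$ is even.

\subsection{A residual Eisenstein series}
Let $f_s\in I(\sigma,s)$ be a holomorphic family. Define
\[
E(g,s)=\sum_{v\in\OO^\times\backslash(\mathcal C\cap\OO^2)}f_s(vg)(1),
\]
where the function $f_s(vg)\in\sigma^\infty$ is evaluated at the base point of $\X$. The sum over primitive $v$ is the usual cuspidal Eisenstein series. The full sum is its product with $\sum\tau_\sigma(n)n^{-s-3/2}$, which is holomorphic at $s=1/2$.

We use the following standard facts (see \cite[Ch.~IV]{MW}, and \cite{La} for smooth vectors). The series converges for large $\Re s$ and continues meromorphically. It has at most a simple pole at $s=1/2$. The residue there depends only on $f=f_{1/2}$, is continuous in $f$, and has uniform moderate growth. We put
\[
\mathcal Rf=\rho^{-1}\res_{s=1/2}E(\cdot,s),\qquad\rho^{-1}=\zeta^S(2)\prod_{p\in S}(1+1/p).
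\]

\subsection{Restriction to $\X\times\X$}
Let $\Psi\in\sigma^\infty$ and $\kappa\in C_c^\infty(\SL_2(\R))$, and let $A$ be the operator of $\kappa$. Define $f_s\in I(\sigma,s)$ by
\begin{equation}\label{eq:section}
f_s(b\,(1,u))=|\nr b|^{-s-3/2}\kappa(u)\,b\Psi\qquad(b\in\GL_2(\R),\ u\in\SL_2(\R)),
\end{equation}
and by zero on the rest of $\mathcal C$.

\begin{proposition}\label{prop:restrict}
The function $(x,y)\mapsto\mathcal Rf(\diag(x,y))$ on $\X\times\X$ is the kernel of the operator $\sum_{\pi\in A_0}\iota_\pi\Psi^\pi A$.
\end{proposition}

\begin{proof}
The kernel of $\Psi A$ is $\mathcal K(x,y)=\Psi(x)\sum_{\gamma\in\OO^1}\kappa(x^{-1}\gamma y)$. The terms of $E$ are indexed by $n\geq1$ and pairs $(\alpha,\beta)\in\OO^1\backslash(\OO_n\times\OO_n)$. Therefore
\[
E(\diag(x,y),s)=\sum_{n\geq1}n^{-s-3/2}\sum_{\alpha,\beta\in\OO^1\backslash\OO_n}\mathcal K(\alpha x,\beta y).
\]
This is the kernel of $\sum n^{-s-3/2}\mathcal T_n\Psi A\mathcal T_n$. Its matrix entry at $\varphi\in\pi$, $\varphi'\in\pi'$ is $\langle\Psi A\varphi,\varphi'\rangle$ times
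\[
\sum_{n}\frac{\tau_\pi(n)\tau_{\pi'}(n)}{n^{s+3/2}}=\frac{L^S(s+\half,\pi\times\pi')}{\zeta^S(2s+1)}\prod_{p\in S}\Big(1-\frac{\tau_\pi(p)\tau_{\pi'}(p)}{p^{s+3/2}}\Big)^{-1}.
\]
For $\pi,\pi'\in A_0$, the residue at $s=1/2$ vanishes unless $\pi=\pi'$, in which case it is $\rho\,\iota_\pi$.

It remains to consider the constants. If only $\varphi'$ is constant, the $L$-function becomes $L^S(s,\pi)L^S(s+1,\pi)$, which is entire. The same holds with the roles reversed. If both are constant, then $\langle\Psi A\varphi,\varphi'\rangle=0$.
\end{proof}

\subsection{The constant term}

\begin{proposition}\label{prop:const}
For any $f\in I(\sigma,\half)$, the constant term of $\mathcal Rf$ along $N$ is
\[
g\mapsto c_0\,L^S(\half,\sigma)\,Mf(v_0g)(1),\qquad c_0=\frac{2^{\#S}}{4D}\prod_{p\in S}\Big(1+\frac1p\Big).
\]
\end{proposition}

\begin{proof}
The vectors in $Bv_0$ contribute $\sum\tau_\sigma(n)n^{-s-3/2}\cdot f_s(v_0g)(1)$, which has no pole at $1/2$.

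Every other vector is uniquely of the form $\alpha\,(z,z-1)$, with $0\neq\alpha\in\OO$, $z\in\alpha^{-1}\OO$ and $\tr z=1$. We have $(z,z-1)=(z-\half)v_0-v_\infty$, and $n(Z)$ acts by $z\mapsto z+Z$. After averaging over $\OO^0\backslash\g$, these vectors contribute
\begin{equation}\label{eq:ct}
\frac1{2D}\sum_{n\geq1}n^{-s-3/2}\sum_{\alpha\in\OO^1\backslash\OO_n}\nu(\alpha)\,Mf_s(v_0g)(\alpha).
\end{equation}
Here $\nu(\alpha)$ is the number of admissible $z$ modulo $\OO^0$. Write $\tr(\alpha\OO)=e\Z$ with $e\geq1$. Since $[\alpha^{-1}\OO:\OO]=n^2$ and $\tr(\alpha^{-1}\OO)=(e/n)\Z$, we get $\nu(\alpha)=ne$.

The sum in \eqref{eq:ct} is $Mf_s(v_0g)(1)$ times an Euler product, which we now compute. At $p\notin S$, write $\alpha=p^a\alpha_0$, where $\alpha_0$ is indivisible by $p$ and has norm $p^j$. Then $\nu=p^{3a+j}$. By \eqref{eq:primitive}, these primes together give
\[
\zeta^S(2s)\,L^S(s,\sigma)/\zeta^S(2s+1).
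\]
At $p\in S$, there is one class of each norm $p^j$. It acts trivially on $\sigma$ and has $e=p^{\lceil j/2\rceil}$. The local factor is thus $(1+p^{1/2-s})/(1-p^{-2s})$.

The full product has residue $2^{\#S-1}L^S(\half,\sigma)/\zeta^S(2)$. Dividing by $2D\rho$ gives the claim.
\end{proof}

\section{Estimates for twisted periods}

\subsection{Statement}
For a function $F$ on $\Gamma_U\backslash U(\R)$, put
\[
\mathcal P_T(F)=\int_\X\int_\X F(\diag(x,y)a_T)\,\Psi_3(x)\,dx\,dy .
\]

\begin{proposition}\label{prop:period}
There is $0<\delta\leq1/4$, depending at most on $B$, such that
\[
\mathcal P_T(\mathcal Rf_1\cdot\overline{\mathcal Rf_2})=\frac{c_0^2\,\mathcal L}{\zeta^S(2)}\cdot\frac{J(f_1,f_2)}T+O(T^{-1-\delta}),
\]
uniformly for $f_i$ in bounded subsets of $I(\sigma_i,\half)$.
\end{proposition}

For each $T$, the left side and the main term are continuous sesquilinear forms on Fr\'echet spaces. By the uniform boundedness principle, it suffices to treat fixed $f_1,f_2$.

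Fix a smooth function $\chi$ on $(0,\infty)$ that equals $0$ on $(0,2]$ and $1$ on $[3,\infty)$. Put
\[
c=c_0^2\,L^S(\half,\sigma_1)L^S(\half,\sigma_2)\,Mf_1\cdot\overline{Mf_2},\qquad
F^\sharp(g)=\sum_{\substack{v\in\OO^\times\backslash(\mathcal C\cap\OO^2)\\\text{primitive}}}\chi(\htt(vg))\,c(vg)(1).
\]
Since $B$ is a division algebra, $|\nr h(v,v')|\geq1$ for distinct terms $v,v'$ of this sum. By \eqref{eq:separate}, at most one term is nonzero at any $g$. High in the Siegel set, $F^\sharp$ is therefore the product of the constant terms of $\mathcal Rf_1$ and $\overline{\mathcal Rf_2}$.

A function of uniform moderate growth differs from its constant term by a function that decreases rapidly on the Siegel set \cite[I.2]{MW}. Hence
\[
F^\flat=\mathcal Rf_1\cdot\overline{\mathcal Rf_2}-F^\sharp
\]
decreases rapidly, together with all its derivatives. Proposition \ref{prop:period} thus follows from Lemmas \ref{lem:sharp} and \ref{lem:flat} below.

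\subsection{Main term estimates}

\begin{lemma}\label{lem:sharp}
With $\lambda(v)=\int_\X c(v)\Psi_3$, we have
\[
\mathcal P_T(F^\sharp)=\frac{L^S(\half,\sigma_3)}{\zeta^S(2)}\cdot\frac1T\int_\g\lambda(v(Y))\,dY+O(T^{-5/4}).
\]
\end{lemma}

\begin{proof}
The terms of $F^\sharp$ are indexed by the primitive pairs $(\alpha,\beta)\in\OO^1\backslash(\OO_n\times\OO_n)$. Primitivity forces $(n,D)=1$, since $\OO\otimes\Z_p$ is a local ring for $p\in S$.

For $p^j\,\|\,n$ with $j\geq1$, primitivity says that $\alpha\Z_p^2+\beta\Z_p^2=\Z_p^2$. This means that both lattices have cyclic quotient, and that their images modulo $p$ are distinct. Given the first lattice, there are $p^j$ choices for the second. So $\alpha$ runs over the cosets defining $\mathcal T_n^*$, and for each $\alpha$ there are $n$ classes $\beta\OO^1$.

For each class, unfold the $y$-integral to $\SL_2(\R)$ and substitute $u=(\alpha x)^{-1}\beta y$. Then $(\alpha x,\beta y)a_T=\alpha x\,v$, where $v=(1,u)a_T$. Moreover,
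\[
c(\alpha x\,v)(1)=n^{-2}c(v)(\alpha x),\qquad\htt(\alpha x\,v)=\htt(v)/n .
\]
Since $\mathcal T_n^*$ is self-adjoint, we obtain
\[
\mathcal P_T(F^\sharp)=\int_{\SL_2(\R)}\Sigma\big(\htt((1,u)a_T)\big)\,\lambda((1,u)a_T)\,du,\qquad
\Sigma(y)=\sum_{(n,D)=1}\frac{\tau^*_{\sigma_3}(n)}n\,\chi\Big(\frac yn\Big).
\]

The transform $\widetilde\chi(z)=\int_0^\infty\chi(y)y^{-z-1}dy$ continues meromorphically and decays rapidly in vertical strips. Its only pole is at $z=0$, with residue $1$. By \eqref{eq:primitive},
\[
\Sigma(y)=\frac1{2\pi i}\int_{(2)}\frac{L^S(\half+z,\sigma_3)}{\zeta^S(2+2z)}\,\widetilde\chi(z)\,y^z\,dz=\frac{L^S(\half,\sigma_3)}{\zeta^S(2)}+O(y^{-1/4})
\]
for all $y>0$. We conclude by Lemma \ref{lem:height}.
\end{proof}

\subsection{Error estimates}
We first count points on the quadric $Q=1$ in $M_2(\R)^2\cong\R^8$.

\begin{lemma}\label{lem:count}
There is $\delta>0$ with the following property. For each $\phi\in\mathcal S(\R^8)$, there are numbers $N_0(T)$ and $d$ such that, for all $g$ in the real orthogonal group of $Q$,
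\[
\sum_{v\in\OO^2,\ Q(v)=1}\phi(T^{-1/2}vg)=N_0(T)+O(T^{2-\delta}|g|^d).
\]
\end{lemma}

\begin{proof}
Let $\omega$ be the Weil representation of $\SL_2(\mathbb A)$ attached to $Q$. Let $\boldsymbol\phi$ be the product of $v\mapsto\phi(vg)$ with the characteristic function of $\widehat\OO^2$. Writing $P_0$ for the Borel subgroup of $\SL_2$, consider
\[
\theta(r)=\sum_{v\in B^2}\omega(r)\boldsymbol\phi(v),\qquad
\mathcal E(r)=\sum_{\gamma\in P_0(\Q)\backslash\SL_2(\Q)}\omega(\gamma r)\boldsymbol\phi(0).
\]
The Siegel--Weil series $\mathcal E$ converges absolutely, because $Q$ has more than four variables \cite{We}. It does not depend on $g$, since $g$ commutes with $\omega$ and fixes the origin.

On a Siegel set, both $\theta$ and $\mathcal E$ equal $\omega(r)\boldsymbol\phi(0)$, up to an error bounded by a Schwartz seminorm of $\phi(\cdot\,g)$. The same applies to their derivatives. So $\theta-\mathcal E$ is a function on a fixed congruence quotient of $\SL_2(\R)$, and each of its derivatives is bounded by a power of $|g|$.

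Exponential mixing gives the effective equidistribution of long closed horocycles, with smooth weights (see \cite{KM}, \cite[\S9]{Ve}). The weight $e^{-2\pi ix}$ has mean zero, so
\[
\int_0^1(\theta-\mathcal E)\left(\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}T^{-1/2}&0\\0&T^{1/2}\end{pmatrix}\right)e^{-2\pi ix}\,dx\ll T^{-\delta}|g|^d .
\]
The contribution of $\theta$ is $T^{-2}$ times the sum in the lemma. That of $\mathcal E$ is independent of $g$.
\end{proof}

\begin{lemma}\label{lem:flat}
If $F$ and all its derivatives decrease rapidly, then $\mathcal P_T(F)\ll T^{-1-\delta}$.
\end{lemma}

\begin{proof}
Such functions form a smooth Fr\'echet representation of $U(\R)$. By the Dixmier--Malliavin theorem \cite{DM}, we may assume that $F(g)=\int F_1(gg')\psi(g')\,dg'$, where $F_1$ is of the same kind and $\psi\in C_c^\infty(U(\R))$.

The stabilizer of $(1,0)$ in $U(\R)$ is $\diag(1,\SL_2(\R))$. Let $\psi_T$ be the density of the image of $\psi(g')\,dg'$ under $g'\mapsto(1,0)a_Tg'$, with respect to the quotient measure on $\{Q=1\}$. Unfolding and Lemma \ref{lem:orbits} give
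\begin{equation}\label{eq:unfold}
\mathcal P_T(F)=\int_{\Gamma_U\backslash U(\R)}F_1(g)\int_\X\Psi_3(x)\sum_{v\in\OO^2,\ Q(v)=1}\psi_T(x^{-1}vg)\,dx\,dg .
\end{equation}

We claim that there is a fixed $\phi\in C_c^\infty(\R^8)$ with
\begin{equation}\label{eq:fixedphi}
\psi_T(v)=T^{-3}\phi(T^{-1/2}v)\qquad(T\geq1).
\end{equation}
Put $v^\tau=\half\tau v_0-v_\infty$. This vector has rank two, $Q(v^\tau)=\tau$, and $(1,0)a_T=T^{1/2}v^{1/T}$. The map $(\tau,g')\mapsto v^\tau g'$ is a submersion into $\R^8$, since the orbits are open in the level sets of $Q$.

Choose $\chi_0\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$. The image of $\chi_0(\tau)\psi(g')\,d\tau\,dg'$ has a smooth, compactly supported density $\phi$. Disintegrating along $Q$, we see that for $0\leq\tau\leq1$ the image of $\psi\,dg'$ under $g'\mapsto v^\tau g'$ is $\phi(v)\,\delta_0(Q(v)-\tau)\,dv$. Dilation by $T^{1/2}$ carries $\delta_0(Q-1/T)\,dv$ to $T^{-3}\delta_0(Q-1)\,dv$. After rescaling $\phi$ by a constant, this gives \eqref{eq:fixedphi}.

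Now apply Lemma \ref{lem:count} to the isometry $v\mapsto x^{-1}vg$, with $x$ in a compact set and $g$ in the Siegel set. The term $N_0(T)$ contributes nothing to \eqref{eq:unfold}, because $\Psi_3$ has mean zero. The error contributes $O(T^{-3}T^{2-\delta})$, because $F_1$ decreases rapidly.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cubic}}
Apply \eqref{eq:section}, at $s=1/2$, to the first admissible family and $\Psi_1$. Call the result $f$, and define $f_{1,T}\in I(\sigma_1,\half)$ by $f(v)=Tf_{1,T}(va_T)$. With $b=1-Y/2T$, formula \eqref{eq:dilate} gives
\[
f_{1,T}(v(Y))=T^{-3}f(v(Y/T))=|\nr b|^{-2}\,T^{-3}\kappa_T\big(b^{-1}(1+Y/2T)\big)\,b\Psi_1 .
\]
The Cayley transform agrees with the exponential map to first order. So this equals $\phi_1(Y)\Psi_1+O(1/T)$ in $\mathcal S(\g,\sigma_1^\infty)$. By \S\ref{sec:induced}, we get $f_{1,T}=f_1+O(1/T)$ in $I(\sigma_1,\half)$, with $f_1$ as in Lemma \ref{lem:J}. Define $f_{2,T}=f_2+O(1/T)$ in the same way, from the second family and $\overline{\Psi_2}$.

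By Proposition \ref{prop:restrict}, the operators
\[
\mathcal D_1=\sum_\pi\iota_\pi\Psi_1^\pi A_1,\qquad\mathcal D_2=\sum_\pi\iota_\pi(\overline{\Psi_2})^\pi A_2
\]
have smooth kernels $T\,\mathcal Rf_{i,T}(\diag(x,y)a_T)$. By Proposition \ref{prop:period}, the left side of Theorem \ref{thm:cubic} is
\[
\frac1T\tr(\Psi_3\mathcal D_1\mathcal D_2^*)=T\,\mathcal P_T(\mathcal Rf_{1,T}\cdot\overline{\mathcal Rf_{2,T}})=\frac{c_0^2\,\mathcal L}{\zeta^S(2)}\,J(f_1,f_2)+O(T^{-\delta}).
\]
Finally, $V/\zeta^S(2)=2D\prod_{p\in S}(1+1/p)^{-1}$, so $c_0^2V/\zeta^S(2)=c_B/8$. Lemma \ref{lem:J} completes the proof.\qed

\part{Application to microlocal lifts}

\section{Archimedean preliminaries}

\subsection{Coordinates}
The principal symbols of $W$, $E_\pm$ and $\Lambda$ are
\[
W(\xi)=\frac{\xi_2-\xi_3}2,\qquad E_\pm(\xi)=\xi_1\pm i\,\frac{\xi_2+\xi_3}2,\qquad\Lambda(\xi)=-\xi_1^2-\xi_2\xi_3 .
\]
On either side of the cone $\Lambda(\xi)=0$, we use the coordinates $t=t(\xi)$, $u=W(\xi)/t$ and $\theta=\arg E_+(\xi)$. Then
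\begin{equation}\label{eq:dxi}
d\xi=2t^2\,dt\,du\,d\theta .
\end{equation}

\subsection{Operator calculus}

\begin{lemma}\label{lem:calculus}
Let $b\in C_c^\infty(\R^2)$. There is an admissible family with symbol $b(W(\xi),\Lambda(\xi))$ whose operator multiplies each vector of weight $q$ in $\pi$ by
\[
b(q/T,\Lambda_\pi/T^2)+O_j\big((T+|q|+t_\pi)^{-j}\big)\qquad\text{for every }j.
\]
Composing with $E_\pm/T$ preserves admissibility and multiplies the symbol by $E_\pm(\xi)$.
\end{lemma}

\begin{proof}
The operator $b(W/T,\Lambda/T^2)$ is a smooth, compactly supported function of the commuting invariant operators $W/T$ and $(2W^2-\Lambda)/T^2$. The second of these is elliptic.

Express the operator by Fourier inversion, in terms of rotations and the wave group. By finite propagation speed, it agrees up to the stated error with a convolution operator whose kernel is supported near the identity. By the semiclassical functional calculus \cite[Ch.~8]{DS}, it is pseudodifferential, with small parameter $1/T$ and the stated principal symbol. For a convolution operator, this is the condition of admissibility. The last assertion follows by differentiating the kernel.
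\end{proof}

\subsection{Calculations with raising and lowering operators}
Each $\pi$ has an orthonormal basis of weight vectors $e_q$ with
\[
E_+e_q=r(q)e_{q+1},\qquad E_-e_{q+1}=r(q)e_q,\qquad\epsilon e_q=\pm e_{-q},
\]
where $r(q)=((q+\half)^2-\Lambda_\pi)^{1/2}$ and the sign is independent of $q$. For $\Psi$ of weight $\ell$, put $m(q;\Psi)=\langle\Psi e_q,e_{q+\ell}\rangle$. Then $m(q;\epsilon\Psi)=m(-q;\Psi)$. The Leibniz rule gives
\begin{align}
m(q;E_+\Psi)&=r(q+\ell)\,m(q;\Psi)-r(q)\,m(q+1;\Psi),\label{eq:r1}\\
m(q+1;E_-\Psi)&=r(q+\ell)\,m(q+1;\Psi)-r(q)\,m(q;\Psi).\label{eq:r2}
\end{align}
Eliminating $m(q+1;\Psi)$, we get
\begin{equation}\label{eq:r3}
r(q+\ell)\,m(q;E_+\Psi)+r(q)\,m(q+1;E_-\Psi)=\ell(2q+\ell+1)\,m(q;\Psi).
\end{equation}
We write $t=t_\pi$. The symbol $\sim$ denotes an asymptotic expansion to all orders as $t\to\infty$.

\begin{lemma}\label{lem:entries}
Let $\sigma$ be even. There are bounded numbers $c_\sigma(\pi)$, defined for $\Lambda_\pi<0$, such that each weight vector $\Psi\in\sigma$ satisfies
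\[
m(q;\Psi)\sim c_\sigma(\pi)\sum_{j\geq0}b_j(q/t;\Psi)\,t^{-j},
\]
uniformly for bounded $q/t$. The $b_j$ are smooth and independent of $\pi$. We have $b_0(0;\Psi)=0$ if $\Psi$ has odd weight, and $b_0(0;\Psi^0)=1$ for some $\Psi^0\in\sigma$ of even weight.
\end{lemma}

\begin{proof}
The ratio $r(q)/t$ is a smooth positive function of $(q/t,1/t)$. By \eqref{eq:r3}, expansions for $E_-\Psi$ and $\Psi$ yield one for $E_+\Psi$, and
\[
b_0(0;E_+\Psi)=-b_0(0;E_-\Psi).
\]
Negative weights are reached by applying $\epsilon$. It is therefore enough to start the induction. Let $\Psi^0$ have the least nonnegative weight $\ell$ in $\sigma$. This weight is even. Put $c_\sigma(\pi)=m(0;\Psi^0)$.

If $\sigma$ is a discrete series, then $E_-\Psi^0=0$. By \eqref{eq:r2},
\[
m(q;\Psi^0)=c_\sigma(\pi)\prod_{j=0}^{\ell-1}\frac{r(j)}{r(q+j)},
\]
which has the required form.

Otherwise $\ell=0$ and $E_-E_+\Psi^0=-\Omega\Psi^0$, where $\Omega=\Lambda_\sigma-1/4$. Put $x_q=m(q;\Psi^0)$ and $y_q=m(q;E_+\Psi^0)$. By \eqref{eq:r1} and \eqref{eq:r2},
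\begin{equation}\label{eq:system}
y_q=r(q)(x_q-x_{q+1}),\qquad r(q+1)\,y_{q+1}=r(q)\,y_q-\Omega\,x_{q+1}.
\end{equation}
Since $\epsilon\Psi^0=\Psi^0$, we have $x_{-1}=x_1$. Hence $y_0=-\Omega x_0/(2r(0))$, which is $x_0$ times a smooth function of $1/t$ vanishing at zero.

One step of \eqref{eq:system} is given by a matrix $1+t^{-1}\mathcal M(q/t,1/t)$, with $\mathcal M$ smooth. Substituting a formal series gives linear differential equations that determine the $b_j$ one after another. The first $J$ terms satisfy each step with error $O(t^{-J-1})$. A product of $O(t)$ matrices of the form $1+O(1/t)$ is bounded, so the total error is $O(t^{-J})$.
\end{proof}

Take $e_0=\varphi_0$. The recursion defining $\varphi_q$ shows that $\varphi_q$ is $e_q$ times a smooth function of $1/t$, equal to $1$ at zero. Consequently
\begin{equation}\label{eq:mu}
\mu_\pi(\Psi)\sim c_\sigma(\pi)\Big(b_0(0;\Psi)+\sum_{j\geq1}b_j'(\Psi)\,t^{-j}\Big),
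\end{equation}
with coefficients $b_j'(\Psi)$ independent of $\pi$.

\section{Proofs of main results}

\subsection{Proof of Theorem \ref{thm:maass}}\label{sec:proof}
By linearity, we may assume that each $\Psi_i$ is a weight vector. Put
\[
c(\pi)=\prod_ic_{\sigma_i}(\pi),\qquad\beta(u)=\prod_ib_0(u;\Psi_i),\qquad\mathcal Z_T(k)=\sum_{\Lambda_\pi<0}\iota_\pi^2\,k(t_\pi/T)\,c(\pi).
\]
Write $k_j(t)=t^{-j}k(t)$. By Weyl's law and the polynomial bound for $\iota_\pi$, there is an integer $d$ such that $\mathcal Z_T(k)\ll T^d$ for every $k$, even with absolute values inside the sum.

Suppose first that the three weights are even, with sum $L$. Fix $\alpha\in C_c^\infty(\R)$, and define
\[
b(tu,-t^2)=\frac{\alpha(u)\,k(t)}{t}\,\big(t\sqrt{1+u^2}\big)^{-|L|}\qquad(t>0),
\]
with $b=0$ elsewhere. Let $A_1$ be the operator of Lemma \ref{lem:calculus}, followed by $(E_\mp/T)^{|L|}$. The sign is chosen so that $A_1$ changes weights by $-L$. Let $A_2$ come from a real function equal to $1$ on the support of $b$. We evaluate both sides of Theorem \ref{thm:cubic}.

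On the left, the trace on $\pi$ is a sum over $q$. Each term is an entry of $A_1$ times three entries $m(q+O(1);\Psi_i)$. By Lemma \ref{lem:entries} and Euler--Maclaurin summation,
\[
\frac1T\tr(\Psi_3^\pi\Psi_1^\pi A_1A_2^*\Psi_2^\pi)\sim c(\pi)\,k(t_\pi/T)\sum_{j\geq0}I_j\,t_\pi^{-j},\qquad I_0=\int\alpha\beta,
\]
where the $I_j$ do not depend on $\pi$, $T$ or $k$. The errors from Lemma \ref{lem:calculus} are negligible when summed over all $\pi$.

On the right, $a_1(\xi)C_\xi$ is $K^1$-invariant, since the weights cancel. Let $C(u)$ be the value of $C_\xi$ at $\theta=0$. It does not depend on $t$, and it is continuous in $u$ by \eqref{eq:three}. Using \eqref{eq:dxi}, we obtain
\begin{equation}\label{eq:boot}
\sum_{j=0}^{d}I_j\,T^{-j}\mathcal Z_T(k_j)=\frac{c_B\mathcal L}4\int\alpha(u)C(u)\,du\int k(t)\frac{dt}t+O(T^{-\delta}).
\end{equation}

Apply this first to $\Psi_i=\Psi_i^0$. Then $\beta(0)=1$, so we may choose $\alpha$ with $I_0\neq0$. Suppose that $\mathcal Z_T(k)\ll T^e$ for all $k$, where $e\geq1$. Then \eqref{eq:boot} gives $\mathcal Z_T(k)\ll T^{e-1}$ for all $k$. Starting from $e=d$, we reach $\mathcal Z_T(k)\ll1$. One more application of \eqref{eq:boot} gives a constant $\mathcal Z$ with
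\begin{equation}\label{eq:Z}
\mathcal Z_T(k)=\mathcal Z\int k(t)\frac{dt}t+O(T^{-\delta})\qquad\text{for all }k.
\end{equation}

By \eqref{eq:mu} and \eqref{eq:Z}, for arbitrary weight vectors $\Psi_i$, the left side of Theorem \ref{thm:maass} equals
\[
\beta(0)\,\mathcal Z\int k(t)\frac{dt}t+O(T^{-\delta}).
\]
If some $\Psi_i$ has odd weight, then $\beta(0)=0$. In that case $w\Psi_i=-\Psi_i$, so $\Psi_i^\sym=0$, and the theorem holds.

If all the weights are even, we insert \eqref{eq:Z} into \eqref{eq:boot} and let $T\to\infty$. Since $\alpha$ is arbitrary, we get $\beta(0)\mathcal Z=c_B\mathcal L\,C(0)/4$. At $u=\theta=0$ we have $\xi=(t,0,0)$ and $\mathcal W_\xi=Hw$. Each $\Psi_i$ is fixed by $w$, and $H$ consists of the elements $g_u$ and $\epsilon g_u$. Hence
\[
C(0)=4\,C(\Psi_1^\sym,\Psi_2^\sym,\Psi_3)=4\,C(\Psi_1^\sym,\Psi_2^\sym,\Psi_3^\sym).
\]
This completes the proof.\qed

\subsection{The holomorphic analogue}
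Let $\pi$ have lowest weight $q_0=t+1/2$. Let $\Psi\in\sigma$ be $K$-invariant, and put $\Omega=\Lambda_\sigma-1/4$ and $z_n=m(q_0+n;\Psi)$. Then $z_0=\mu_\pi(\Psi)$. For $n\geq0$, the system \eqref{eq:system} becomes
\[
(n+1)(n+2q_0)(z_{n+1}-z_n)-n(n+2q_0-1)(z_n-z_{n-1})=\Omega z_n .
\]
The operator on the left sends $\binom nj$ to $j(j+1)\binom nj+j(2q_0+j-1)\binom n{j-1}$. Therefore
\[
z_n=\mu_\pi(\Psi)\sum_{j\geq0}\ \prod_{i=0}^{j-1}\frac{\Omega-i(i+1)}{(i+1)^2}\cdot\frac{n-i}{2q_0+i}.
\]
For $0\leq n\leq t$, the $j$th term is $O(2^{-j})$, so the terms with $j>t^{1/2}$ are negligible. The others are smooth functions of $(n/t,1/t)$, with derivatives of any fixed order $O((2/3)^j)$. Taylor expansion gives
\[
m(q;\Psi)\sim\mu_\pi(\Psi)\sum_{j\geq0}b_j(q/t;\Psi)\,t^{-j}\quad(q_0\leq q\leq2t),\qquad b_0(1;\Psi)=1 .
\]

We now repeat \S\ref{sec:proof}, summing over discrete series. We take $c(\pi)=\prod_i\mu_\pi(\Psi_i)$, $L=0$, and $b(tu,t^2)=\alpha(u)k(t)/t$, with $\alpha\in C_c^\infty(0,2)$. The endpoint $q=q_0$ affects only the $I_j$ with $j\geq1$. So \eqref{eq:boot} holds, with the $u$-integrals taken over $u\geq1$.

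We deduce \eqref{eq:Z}, with $\mathcal Z=c_B\mathcal L\,C(1)/4$. At $u=1$ we have $\mathcal W_\xi=K^1\epsilon$, so
\[
C(1)=\frac{(2\pi)^2}V\int_\X\Psi_1\Psi_2\Psi_3 .
\]
This proves Theorem \ref{thm:hol}.\qed

\section{Concluding remarks}
Nothing in this section is used above.

\subsection{The variance}
We indicate how the constant of \cite{N} arises here, as a check on our normalizations. The trace of $\overline{\Psi_2}\,\mathcal D_1$ involves $\mathcal Rf_{1,T}$ only at the points $\diag(x,x)a_T$. These lie at height $T$ in the cusp, so the trace is read off from Proposition \ref{prop:const}. For $w$-invariant observables, the measure computation in Lemma \ref{lem:J} then leads to
\[
\frac1T\sum_{\Lambda_\pi<0}\iota_\pi k\Big(\frac{t_\pi}T\Big)\mu_\pi(\Psi_1)\overline{\mu_\pi(\Psi_2)}\longrightarrow\frac{c_0}\pi\,L^S(\half,\sigma_1)\int_H\langle g\Psi_1,\Psi_2\rangle\,dg\int k(t)\,dt .
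\]
We have $c_0/\pi=2^{\#S}\zeta^S(2)/(2\pi V)$, which is the constant in \cite[Thm.~1]{N}.

\subsection{Heuristics}\label{sec:heur}
Model an eigenfunction by a real Gaussian combination of nearby eigenfunctions in the same symmetry class. There are $2^{\#S+1}$ classes, so the Heisenberg time of each is $t_H=t\cdot\mathrm{area}/2^{\#S+1}$.

For symmetric observables, the model predicts that the variance of a matrix element is $2/t_H$ times the classical variance. It predicts that the third cumulant is $8/t_H^2$ times the classical third cumulant.

Sum these predictions against the Weyl density. The weighted variance of \cite{N} is $\zeta^S(2)\cdot\half L^S(\half,\sigma)$ times the first prediction. The main term of Theorem \ref{thm:maass} is $\zeta^S(2)\prod_i\half L^S(\half,\sigma_i)$ times the second. Thus the factor $\half L^S(\half,\sigma)$, which appears once in the variance, appears once for each observable in the third moment.

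\end{document}
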